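\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{assumptionA}{Assumption A}
\newtheorem*{assumptionB}{Assumption B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\sco}{\mathsf{s}}
\newcommand{\Ent}{\operatorname{Ent}}
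\newcommand{\Var}{\operatorname{Var}}
\newcommand{\daff}{\dim_{\rm aff}}

\begin{document}

\title[Triangular self-affine sets and exact overlaps]{The exact overlaps conjecture for triangular self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A80; Secondary 28A78}
\keywords{Self-affine measures, self-affine sets, Hausdorff dimension, exact overlaps.}

\begin{abstract}
We compute the dimension of triangular planar self-affine sets without any separation condition. If the induced system on the $x$-axis has no exact overlaps and no quadratic shear makes the IFS diagonal, then the Hausdorff and box dimensions equal the minimum of $2$ and the affinity dimension. For non-degenerate diagonally homogeneous systems we find the dimension of every self-affine measure, with exact overlaps allowed.
\end{abstract}

\maketitle

\section{Introduction}

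\subsection{The theme of the paper}
If the linear parts of a planar self-affine iterated function system (IFS) share an eigendirection, then in suitable coordinates the system is
\begin{equation}\label{eq:ifs}
\cS:=\left\{S_i(x,y):=(c_ix+u_i,\ d_ix+b_iy+v_i)\right\}_{i=1}^N,\qquad 0<|b_i|,|c_i|<1 .
\end{equation}
We assume $N\ge2$ and write $\Lambda$ for the attractor. The first coordinates form the self-similar IFS $\cH:=\{x\mapsto c_ix+u_i\}_{i=1}^N$. The system is \emph{diagonally homogeneous} if $c_i=c$ and $b_i=b$ for all $i$.

B\'ar\'any, Rams and Simon \cite{BRS} computed the dimension of diagonally homogeneous systems for certain ranges of $b$ and $c$. For $c>b$ they assumed a transversality condition and an $L^q$ density for the projection to the $x$-axis. For $c<b$ they assumed exponential separation for two auxiliary self-similar systems. We show that no condition of this kind is needed.

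Call $\cS$ \emph{degenerate} if $\Lambda$ lies in a vertical line, or if a change of variables $(x,y)\mapsto(x,y-P(x))$, with $P$ a polynomial of degree at most $2$, makes $\cS$ diagonal. For non-degenerate $\cS$ we prove two results.
\begin{itemize}
\item If $\cH$ has no exact overlaps, then $\dim_{\rm H}\Lambda=\dim_{\rm B}\Lambda=\min\{2,\daff\cS\}$. No homogeneity is required (Theorem~\ref{thm:set}).
\item If $\cS$ is diagonally homogeneous, then the dimension of every self-affine measure is an explicit function of $b$, $c$ and two random walk entropies. This holds for all $b$ and $c$, and exact overlaps are allowed (Theorem~\ref{thm:measure}).
\end{itemize}
We do not obtain the formula for the measures of systems which are not diagonally homogeneous.

\subsection{History}
Falconer \cite{Fal} introduced the affinity dimension and proved that, for strong enough contractions, it gives the dimension for almost all translations. Results on individual overlapping systems go back largely to Hochman's theorem \cite{Ho} on exponentially separated self-similar measures. Exponential separation is strictly stronger than the absence of exact overlaps \cite{Ba,BK2}.

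After \cite{BRS}, non-diagonalizable triangular systems were studied by B\'ar\'any, Hochman and Rapaport \cite[Proposition 6.6]{BHR}, under the strong open set condition with direction-$y$ dominating, and by Kolossv\'ary and Simon \cite{KS}, for overlapping carpets. Hochman and Rapaport \cite[Section 1.5]{HR} treated the case when direction-$x$ dominates, under exponential separation and further hypotheses. The main results of \cite{BHR,HR}, and those of \cite{LPZ} in higher dimensions, concern irreducible systems.

In 2026 the exact overlaps conjecture on the line was proved by OpenAI \cite{OA} and, independently, by Kittle and Kogler \cite{KK}. Rapaport \cite{Ra} extended it to diagonal self-affine sets and homogeneous diagonal self-affine measures. These proofs use that the translation part of a long composition lies in a sumset, so that a sum of many independent copies of it has small entropy. As noted in \cite{KK}, this relies on commutativity. For the system \eqref{eq:ifs} the translations and shears generate a Heisenberg group, and the vertical translation is a \emph{quadratic} function of the digits. This is the main difficulty below.

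\subsection{Affinity dimension}
For $s\in[0,2]$ put $\psi_s(c,b):=|c|^{\min\{s,1\}}|b|^{\max\{s-1,0\}}$. By Falconer and Miao \cite{FM},
\begin{equation}\label{eq:aff}
\min\{2,\daff\cS\}=\sup\Big\{s\in[0,2]:\max\Big(\sum_i\psi_s(c_i,b_i),\sum_i\psi_s(b_i,c_i)\Big)\ge1\Big\}.
\end{equation}
This number bounds the upper box dimension of $\Lambda$ from above \cite{Fal}. In the diagonally homogeneous case we say that direction-$x$ dominates if $|c|>|b|$, and that direction-$y$ dominates if $|c|<|b|$.

\subsection{Notation}
Fix a probability vector $\mathbf p$ with positive entries. Let $\ii=(i_1,i_2,\dots)$ be a sequence of independent digits with law $\mathbf p$, and let $\sigma$ be the shift. We write $\ii|_n=(i_1,\dots,i_n)$ and $S_{\ii|_n}=S_{i_1}\circ\dots\circ S_{i_n}$. Put
\[
(x_n,y_n):=S_{\ii|_n}(0),\qquad \xi=(x,y):=\lim_{n\to\infty}(x_n,y_n).
\]
The law of $\xi$ is the self-affine measure $\nu$, and the law of $x$ is denoted by $\nu_x$. An IFS has \emph{no exact overlaps} if distinct words give distinct maps.

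We write $H$ for Shannon entropy, $\Ent$ for differential entropy and $I$ for mutual information, with natural logarithms. The letter $Z$ denotes a standard Gaussian variable or vector, independent of everything else. Integer parts of vectors are taken coordinatewise. Constants $C$ may change from line to line.

\subsection{The lifted system and non-degeneracy}
As in \cite{BRS}, we let the maps act also on the slope $z$ of a line:
\[
\widetilde S_i(x,y,z):=\Big(S_i(x,y),\frac{b_iz+d_i}{c_i}\Big),\qquad W_i(x,z):=\Big(c_ix+u_i,\frac{b_iz+d_i}{c_i}\Big).
\]
The line $z=P'(x)$ is invariant under $W_i$ exactly when $P(c_ix+u_i)-b_iP(x)-d_ix$ is constant. A vertical line is invariant exactly when its abscissa is fixed by $x\mapsto c_ix+u_i$. Hence \emph{$\cS$ is degenerate if and only if the maps $W_i$ have a common invariant line.}

\begin{lemma}\label{lem:sub}
Let $\cS$ be non-degenerate. Let $\cW$ be a set of words which is closed under permuting the letters and contains a word in which every letter occurs at least twice. If $b_i=c_i$ for all $i$, assume also that $\sum_kd_{w_k}/c_{w_k}\ne0$ for some $w\in\cW$. Then $\{S_w\}_{w\in\cW}$ is non-degenerate.
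\end{lemma}

\begin{proof}
Suppose that a line with direction $E$ is invariant under all $W_w$, $w\in\cW$. The linear parts $L_i$ of the $W_i$ commute, so $W_iW_j(W_jW_i)^{-1}$ is the translation by a vector $t_{ij}$. Comparing the words $ijw'$ and $jiw'$, and the words $kijw''$ and $kjiw''$, we get $t_{ij}\in E$ and $L_kt_{ij}\in E$.

The maps of $\cH$ have no common fixed point, so they do not all commute. Thus some $t_{ij}$ is not vertical. It follows that $E$ is not vertical and is invariant under every $L_k$. The $W_k$ then induce commuting affine maps on $\R^2/E$, with slopes $b_k/c_k$. If one of the slopes is not $1$, these maps have a common fixed point, and $\cS$ is degenerate. Otherwise $E$ is horizontal and $W_w$ acts on $\R^2/E$ as the translation by $\sum_kd_{w_k}/c_{w_k}$. This sum must then vanish for every $w\in\cW$, a contradiction.
\end{proof}

\subsection{Lyapunov exponents and entropies}
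Let $\cS$ be diagonally homogeneous. Put $\chi_x:=-\log|c|$ and $\chi_y:=-\log|b|$. The \emph{random walk entropies} of $\cS$ and $\cH$ are
\[
h:=\lim_{n\to\infty}\tfrac1nH(S_{\ii|_n}),\qquad h_x:=\lim_{n\to\infty}\tfrac1nH(x_n).
\]
If $\cH$ has no exact overlaps, both equal $-\sum p_i\log p_i$. The \emph{projection entropies} of Feng and Hu \cite{FH} are $\kappa:=I(i_1;\xi)$ and $\kappa_x:=I(i_1;x)$. Given $\ii|_n$, the points $\xi$ and $\xi\circ\sigma^n$ determine each other. So the chain rule gives $I(\ii|_n;\xi)=n\kappa$ and $I(\ii|_n;x)=n\kappa_x$. Therefore
\begin{equation}\label{eq:hidden}
H(S_{\ii|_n}\mid\xi)=n(h-\kappa)+o(n),\qquad H(x_n\mid x)=n(h_x-\kappa_x)+o(n).
\end{equation}

\section{Theorems on self-similar measures and the Ledrappier--Young formula}

In this section $\cS$ is diagonally homogeneous and $b,c>0$.

\begin{theorem}[Feng--Hu \cite{FH}; OpenAI \cite{OA}, Kittle--Kogler \cite{KK}]\label{thm:line}
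The measure $\nu_x$ is exact dimensional with dimension $\kappa_x/\chi_x$, and $\kappa_x=\min\{h_x,\chi_x\}$.
\end{theorem}

If $c<b$, let $\theta$ be independent of $\ii$ and distributed according to the self-similar measure of $\{\theta\mapsto(c\theta+d_i)/b\}_{i=1}^N$ with weights $\mathbf p$. The law of $-\theta$ is the backward Furstenberg measure of \cite{BRS}.

\begin{theorem}[B\'ar\'any--K\"aenm\"aki \cite{BK}, Feng \cite{Fe}]\label{thm:LY}
The measure $\nu$ is exact dimensional.
\begin{itemize}
\item[(a)] If $c\ge b$, then $\dim\nu=\kappa_x/\chi_x+(\kappa-\kappa_x)/\chi_y$. If $c>b$, the conditional law of $y$ given $x$ is almost surely exact dimensional with dimension $(\kappa-\kappa_x)/\chi_y$.
\item[(b)] If $c<b$, there is a constant $\kappa_*\le\kappa$ such that the conditional law of $y+\theta x$ given $\theta$ is almost surely exact dimensional with dimension $\kappa_*/\chi_y$, and $\dim\nu=\kappa_*/\chi_y+(\kappa-\kappa_*)/\chi_x$.
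\end{itemize}
\end{theorem}

We use two further standard facts. The entropy dimension of a compactly supported exact dimensional measure equals its dimension. A self-similar measure $\rho$ which is not a point mass satisfies
\begin{equation}\label{eq:frostman}
\rho([a-r,a+r])\le Cr^\alpha\qquad\text{for all }a\in\R,\ r>0,
\end{equation}
with some $\alpha>0$; see \cite[Proposition 2.2]{FL}.

\section{The dimension formulas}

We work under one of the following assumptions.

\begin{assumptionA}
(A1) $\cS$ is non-degenerate. (A2) $\cH$ has no exact overlaps.
\end{assumptionA}

\begin{assumptionB}
(B1) $\cS$ is non-degenerate. (B2) $\cS$ is diagonally homogeneous.
\end{assumptionB}

\begin{theorem}\label{thm:set}
Let $\cS$ be an IFS of the form \eqref{eq:ifs} satisfying Assumption A. Then
\[
\dim_{\rm H}\Lambda=\dim_{\rm B}\Lambda=\min\{2,\daff\cS\}.
\]
\end{theorem}

\begin{theorem}\label{thm:measure}
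Let $\cS$ be an IFS of the form \eqref{eq:ifs} satisfying Assumption B, and put $\widehat h_x:=\min\{h_x,\chi_x\}$. Then $\kappa=\min\{h,\widehat h_x+\chi_y\}$, and
\[
\dim\nu=\begin{cases}
\dfrac{\widehat h_x}{\chi_x}+\min\left\{1,\dfrac{h-\widehat h_x}{\chi_y}\right\},&\text{if }|c|\ge|b|,\\[3mm]
\min\left\{\dfrac h{\chi_y},\ 1+\dfrac{h-\chi_y}{\chi_x},\ 1+\dfrac{\widehat h_x}{\chi_x}\right\},&\text{if }|c|<|b|.
\end{cases}
\]
\end{theorem}

For non-degenerate systems, Theorem~\ref{thm:measure} contains the three main theorems of \cite{BRS}. Indeed, transversality excludes exact overlaps in $\cS$, an absolutely continuous $\nu_x$ gives $\widehat h_x=\chi_x$, and exponential separation of $\cH$ gives $h=h_x=\log N$ for uniform weights.

Condition (A1) cannot be omitted, see Example~\ref{ex:parabola}. If (A2) holds and (A1) fails, then $\cS$ is smoothly conjugate to a diagonal system, and such systems are the subject of \cite{Ra}.

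\subsection{The proof of Theorem \ref{thm:set}}
As in \cite{Ra}, we pass to homogeneous subsystems.

\begin{proof}[Proof of Theorem \ref{thm:set}, assuming Theorem \ref{thm:measure}]
Let $0<s<\min\{2,\daff\cS\}$. One of the two sums in \eqref{eq:aff} exceeds $1$. Denote its terms by $\psi_i$ and put $\psi_w:=\prod_k\psi_{w_k}$. The sum $\sum_{|w|=n}\psi_w$ grows exponentially, while the words of length $n$ form only polynomially many classes under permutation of the letters. So there are classes $\cW$ with $\sum_{w\in\cW}\psi_w$ arbitrarily large.

By appending a bounded number of letters we obtain a class $\cW$ which satisfies the hypotheses of Lemma~\ref{lem:sub} and has $\sum_{w\in\cW}\psi_w>1$. Here we use that if $b_i=c_i$ for all $i$, then some $d_j$ is non-zero by (A1). The system $\{S_w\}_{w\in\cW}$ satisfies Assumption B. With uniform weights it has $h=h_x=\log\#\cW$, by (A2). Theorem~\ref{thm:measure} shows that its self-affine measure has dimension $\min\{2,\daff\{S_w\}_{w\in\cW}\}\ge s$. This measure is supported on $\Lambda$.
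\end{proof}

\subsection{The proof of Theorem \ref{thm:measure} modulo three propositions}
Replace $\cS$ by its iterate of order $2N$. This preserves $\nu$, multiplies all entropies and exponents by $2N$, and preserves non-degeneracy by Lemma~\ref{lem:sub}. So \emph{until the end of Section~\ref{sec:first} we assume that Assumption B holds and $b,c>0$.}

\begin{proposition}\label{prop:proj}
If $c<b$, then $\kappa_*=\min\{\kappa,\chi_y\}$.
\end{proposition}

\begin{proposition}\label{prop:vertical}
If $\kappa<\kappa_x+\chi_y$, then $\liminf_n\frac1nH(S_{\ii|_n}\mid x_n,\xi)=0$.
\end{proposition}

\begin{proposition}\label{prop:first}
If $\kappa<\kappa_x+\chi_y$, then $H(x_n\mid\xi)=o(n)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
By \eqref{eq:hidden}, $\kappa\le h$. The chain rule and the lower semicontinuity of mutual information give
\[
I(\ii|_n;\,x,\,y+b^nZ)=\sum_{t=1}^nI(i_1;\,x,\,y+b^tZ)=n\kappa+o(n).
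\]
The left side is at most $n\kappa_x+n\chi_y+O(1)$. Hence $\kappa\le\kappa_x+\chi_y$. If this inequality is strict, then Propositions~\ref{prop:vertical} and \ref{prop:first} and \eqref{eq:hidden} give $\kappa=h$. So $\kappa=\min\{h,\kappa_x+\chi_y\}$. The formulas follow from Theorems~\ref{thm:line} and \ref{thm:LY} and Proposition~\ref{prop:proj}.
\end{proof}

Once the first coordinates of the maps are fixed, the other coordinates depend linearly on the digits. So Proposition~\ref{prop:vertical} can be attacked with the sumset idea of \cite{OA,KK}. This does not work for Proposition~\ref{prop:first}. Two words with very close first coordinates may differ much more in the vertical direction, and we have no control over the scales at which they do so. In Section~\ref{sec:first} we show instead that the uncertainty about $x_n$ persists as the words get longer, until it reaches an exponential scale. There it contradicts the results of Section~\ref{sec:small}.

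\section{Further notation}

We use the quantities $I_t(X)$, $w_t(X)$ and $j_t(X)$ from the Appendix. They are the information in $X$ at scale $\lambda^t$, its increment in $t$, and the normalized Fisher information. The base $\lambda$ will be $b$ or $c$.

\subsection{The Heisenberg group}
Put $\beta:=b/c$. For $X=(u,d,v)\in\R^3$ define
\[
U_X(x,y,z):=(x+u,\ y+dx+v,\ z+d),\qquad D(x,y,z):=(cx,by,\beta z).
\]
Then $U_XU_{X'}=U_{(u+u',\,d+d',\,v+v'+du')}$ and $DU_XD^{-1}=U_{(cu,\beta d,bv)}$. Moreover
\[
G_n:=\widetilde S_{\ii|_n}=U_{(x_n,z_n,y_n)}D^n,\qquad x_n=\sum_{k\le n}c^{k-1}u_{i_k},\quad z_n=\sum_{k\le n}\beta^{k-1}\frac{d_{i_k}}c .
\]
The maps $G_n$ and $S_{\ii|_n}$ determine each other. When $n$ is clear from the context we write $(x',y'):=\xi\circ\sigma^n$. Then
\begin{equation}\label{eq:tail}
x=x_n+c^nx',\qquad y=y_n+c^nz_nx'+b^ny'.
\end{equation}
If $\beta>1$, then $\beta^{-n}z_n$ is bounded. If $\beta<1$, then $z_n$ converges to a bounded random variable $z$.

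\begin{lemma}\label{lem:nondeg}
The variable $x$ has no atoms. If $\beta>1$, then $\theta$ has no atoms. If $\beta=1$, then some $d_i$ is non-zero. If $\beta<1$, then the law of $(x,z)$ gives no mass to any line.
\end{lemma}

\begin{proof}
The first three claims follow from \eqref{eq:frostman} and the fact that the $W_i$ have no common vertical or horizontal invariant line. Let $\beta<1$ and suppose that some line has positive mass. As there are no atoms, there is a finite non-empty set of lines of maximal mass. By stationarity each $W_i$ permutes this set, so a power of $W_i$ fixes each of its lines. Since $W_i$ is a contraction with positive eigenvalues, $W_i$ itself fixes them. This contradicts (B1).
\end{proof}

\subsection{Cells}
There is a unique decomposition
\[
G_n=D^nU_{Q_n}U_{\gamma_n},\qquad Q_n\in\Z^3,\quad\gamma_n\in[0,1)^3 .
\]
We call $Q_n$ the \emph{cell} of $G_n$. We also use the noisy observations $O_t:=G_t(Z)$. Here $Z=(Z_x,Z_y,Z_z)$, and the noises for different $t$ are independent. Put $A(t):=I(\ii|_t;O_t)$.

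\begin{lemma}\label{lem:cell}
\begin{itemize}
\item[(i)] Suppose that we know $\beta^{-n}z_n$ up to an error $R\ge2$, and we know a point $P\in\R^2$ with $|S_{\ii|_n}^{-1}P|\le R$. Then $Q_n$ is known up to $R^{O(1)}$ possibilities. In particular
\[
H(Q_n\mid\xi)\le H(\lfloor\beta^{-n}z_n\rfloor\mid\xi)+O(1).
\]
\item[(ii)] $H(Q_n)=A(n)+O(1)\ge n\kappa-o(n)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Two maps $G,G'$ compatible with the data satisfy $G^{-1}G'=U_{(u,d,v)}$ with $|d|\le2R$. On the plane this map sends a point of norm at most $R$ to another such point. So $u$ and $v$ are $O(R^2)$.

(ii) By (i), applied with $R=2+|Z|$, we have $H(Q_n\mid O_n)=O(1)$. Given $Q_n$, the observation $O_n$ is equivalent to $U_{\gamma_n}Z$, so $I(\ii|_n;O_n\mid Q_n)=O(1)$. By the chain rule $A(n)=\sum_{t=1}^nI(i_1;O_t)$. The first two coordinates of $O_t$ tend to $\xi$ in probability, so $\liminf_tI(i_1;O_t)\ge\kappa$.
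\end{proof}

\subsection{Slices and projections}
Let $(a,V):=(x,y)$ if $\beta<1$, and $(a,V):=(\theta,y+\theta x)$ if $\beta>1$. Let $\rho_a$ be the conditional law of $V$ given $a$. By Theorem~\ref{thm:LY} it is almost surely exact dimensional, with a constant dimension $\varrho$.

Put $a_n:=x'$ in the first case and $a_n:=\theta_n:=\beta^{-n}(\theta+z_n)$ in the second. Then $a_n$ has the same law as $a$. By \eqref{eq:tail}, given $a$ and $\ii|_n$, the variable $V$ is a constant plus $b^n$ times a variable with law $\rho_{a_n}$.

\begin{lemma}\label{lem:family}
Let $\lambda=b$ and suppose that $\varrho<1$.
\begin{itemize}
\item[(i)] $I(\ii|_n;V\mid a,\,V+b^nZ)=o(n)$.
\item[(ii)] There is $\varepsilon_0>0$ with the following property. For every $\varepsilon>0$ there is $M$ such that, for every $t\ge M$,
\[
\PP\Big(\max_{t-M<t'\le t}j_{t'}(\rho_a)\ge\varepsilon_0\Big)\ge1-\varepsilon .
\]
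\end{itemize}
\end{lemma}

\begin{proof}
By (I2), $w_t(\rho_a)\ge\E[w_{t-n}(\rho_{a_n})\mid a]$. So $\overline w_t:=\E w_t(\rho_a)$ is non-decreasing, and its limit is $\varrho\chi_y$. The left side of (i) equals
\[
\sum_{t\ge n}(\overline w_t-\overline w_{t-n})=\sum_{0\le t<n}(\varrho\chi_y-\overline w_t)=o(n).
\]

For (ii) put $R_t(a):=\sum_{t\le t'<t+M}(w_{t'}(\rho_a)-\varrho\chi_y)$. Then $\E R_t\le0$ and $R_t(a)\ge\E[R_0(a_t)\mid a]$. Hence $\E|R_t|\le2\E|R_0|$, and this is $o(M)$ by exact dimensionality. So for large $M$, with probability at least $1-\varepsilon$, one of the $M$ values $w_{t'}(\rho_a)$ is at most $(1+\varrho)\chi_y/2$. Now apply (I3).
\end{proof}

\section{Direction-$x$ dominates}

In this case the cell records the slope of the cylinder, and we must show that the point $\xi$ essentially determines this slope. For irreducible systems such a statement was proved in \cite{HR}. Our second case follows the geometric idea of that proof.

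\begin{proposition}\label{prop:slope}
If $\beta<1$ and $\kappa<\kappa_x+\chi_y$, then $H(Q_n\mid\xi)=o(n)$.
\end{proposition}

By Lemma~\ref{lem:cell} it is enough to show that $H(\lfloor\beta^{-n}z_n\rfloor\mid\xi)=o(n)$.

\subsection{The case $\kappa_x<\chi_x$}
Let $\lambda=b$. We have $\varrho<1$, so Lemma~\ref{lem:family} applies. Condition on $x_n$ and $x'$. Then
\[
\gamma:=b^{-n}y_n+\beta^{-n}z_nx'
\]
takes finitely many values and is independent of $y'$, which has law $\rho_{x'}$. Consider the observations $Y_t:=b^{-n}y+b^tZ=\gamma+y'+b^tZ$.

Fix $\eta>0$ and apply Lemma~\ref{lem:family}(ii) with $\varepsilon=\eta^3$. By Lemma~\ref{lem:taylor} and \eqref{eq:holder}, conditions (G1) and (G2) of the Appendix hold with some $K=K(\eta)$. Here $B_t$ is empty if $x'$ lies in the event of Lemma~\ref{lem:family}(ii), and $B_t=\R$ otherwise. Apply Corollary~\ref{cor:gain} with $T_0=0$ and $T_1=C_0n$, where $C_0$ is any fixed integer, and average over $x_n$ and $x'$. The average of $I(\gamma;Y_{T_1}\mid Y_0)$ is $o(n)$ by Lemma~\ref{lem:family}(i). As $\eta$ is arbitrary,
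\[
I_{C_0n}(\gamma\mid x_n,x')-I_0(\gamma\mid x_n,x')=o(n).
\]
The pair $(\xi,x_n)$ determines $x'$, and it determines $\gamma$ up to $O(1)$. Therefore
\begin{equation}\label{eq:fibre}
H(\lfloor b^{-C_0n}\gamma\rfloor\mid\xi,x_n)=o(n).
\end{equation}

Take two words of length $n$ whose values of $z_n$ differ by at least $\beta^n$. The difference of their values of $\gamma$ is an affine function of $x'$, with slope at least $1$ in modulus. By \eqref{eq:frostman}, all such differences exceed $b^{C_0n}$ in modulus outside an event of probability $CN^{2n}b^{\alpha C_0n}$. This tends to $0$ if $C_0$ is large. So \eqref{eq:fibre} gives $H(\lfloor\beta^{-n}z_n\rfloor\mid\xi,x_n)=o(n)$. Finally $H(x_n\mid x)=o(n)$, by \eqref{eq:hidden} and Theorem~\ref{thm:line}. \qed

\subsection{The case $\kappa_x=\chi_x$}
We show that $z$ is a function of $\xi$. This is enough, since $z-z_n=O(\beta^n)$. Let $\lambda=c$. The numbers $w_t(x)$ are non-decreasing by (I2), so they tend to $\chi_x$. By (I3), $j(x,r)\to0$ as $r\to0$.

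Put $Y_t:=\xi+c^tZ$, with $Z=(Z_x,Z_y)$, and $\sco_t=(\sco_t^x,\sco_t^y):=\E[Z\mid Y_t]$. We claim that
\begin{equation}\label{eq:along}
\E[z^l(Z_x+zZ_y)\mid Y_t]\to0\quad\text{in }L^1,\qquad l=0,1 .
\end{equation}
Fix $T$ and let $n=t-T$. We may replace $z$ by $z_n$ in \eqref{eq:along}. Given $\ii|_n$, the observation $Y_t$ is equivalent to $(x',z_nx'+\beta^ny')+c^TZ$. Let $e$ be the unit vector parallel to $(1,z_n)$. If the term $\beta^ny'$ were absent, the conditional expectation of $\langle Z,e\rangle$ given the observation would have $L^1$ norm at most $\sup_{r\le c^T}j(x,r)^{1/2}$. Restoring this term changes the norm by $O(\beta^nc^{-T})$, because translating a derivative of the Gaussian density is Lipschitz in $L^1$. Letting $t\to\infty$ and then $T\to\infty$, we get \eqref{eq:along}.

For every bounded measurable $m$ we have $\E[m(\xi)Z\mid Y_t]-m(\xi)\sco_t\to0$ in $L^1$. This is clear for uniformly continuous $m$, and follows in general by approximation in $L^2(\nu)$. Put $m_l:=\E[z^l\mid\xi]$. Since $Z$ is independent of $\ii$, \eqref{eq:along} becomes
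\[
\sco_t^x+m_1\sco_t^y\to0,\qquad m_1\sco_t^x+m_2\sco_t^y\to0 .
\]
Hence $\Var(z\mid\xi)\,\sco_t^y\to0$ in $L^1$.

From $z=d_{i_1}/c+\beta z\circ\sigma$ we get $\Var(z\mid\xi)\ge\beta^2\E[\Var(z\mid\xi)\circ\sigma\mid\xi]$. So the event $\{\Var(z\mid\xi)=0\}$ is almost surely contained in its preimage under $\sigma$. By ergodicity it has probability $0$ or $1$. If the probability is $0$, then $\sco_t\to0$ in probability, and hence in $L^2$. By (I3), $w_t(\xi)\to2\chi_x$, and so $\dim\nu=2$. This contradicts Theorem~\ref{thm:LY}(a). Thus $z$ is a function of $\xi$. \qed

\section{Direction-$y$ dominates}

Proposition~\ref{prop:proj} is a counterpart, without separation, of the projection theorem in \cite{BHR}.

\begin{proof}[Proof of Proposition \ref{prop:proj}]
We may assume that $\kappa_*<\chi_y$, and we must show that $\kappa\le\kappa_*$. Let $\lambda=b$. By \eqref{eq:tail},
\[
b^{-n}V=\omega+\theta_nx'+y',\qquad\text{where }\omega:=b^{-n}(y_n+\theta x_n).
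\]
Condition on $\theta$. The vector $\gamma:=(\theta_n,\omega)$ takes finitely many values and is independent of $(x',y')$. Let $\overline x:=\varepsilon_1\lfloor x'/\varepsilon_1\rfloor$, with $\varepsilon_1>0$ to be chosen, and put
\[
Y_t:=(\overline x,\ \omega+\theta_nx'+y'+b^tZ).
\]

Fix a value of $\gamma$ and change it by $(d,v)$. This shifts the second component of $Y_t$ by $dx'+v$. So (G1) holds by Lemma~\ref{lem:taylor}. With $\sco:=\E[Z\mid Y_t]$, computed for the fixed value of $\gamma$, the same lemma gives
\[
\Delta_t\ge b^{-t}\big(\E|(dx'+v)\sco|-2\varepsilon_1|d|\big)-Cb^{-2t}|(d,v)|^2 .
\]
We have $\E\sco^2\ge j_t(\rho_{\theta_n})$. If this is at least $\varepsilon_0$, then Lemma~\ref{lem:anti} gives $\E|(dx'+v)\sco|\ge r|(d,v)|$. Here $r$ depends only on $\varepsilon_0$ and $\nu_x$. Choose $\varepsilon_1=r/4$.

Fix $\eta>0$ and apply Lemma~\ref{lem:family}(ii) with $\varepsilon=\eta^3$. Then (G2) holds with some $K=K(\eta)$ and with sets $B_t$ such that $\PP(\gamma\in B_t)\le\eta^3$ on average over $\theta$. For each fixed integer $C_0$, Lemma~\ref{lem:family}(i) gives
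\[
I(\gamma;Y_{C_0n}\mid Y_0,\theta)\le o(n)+H(\overline x)=o(n).
\]
As $\eta$ is arbitrary, Corollary~\ref{cor:gain} yields
\[
H(\lfloor b^{-C_0n}\gamma\rfloor\mid\theta)\le H(\lfloor\gamma\rfloor\mid\theta)+o(n)=n\kappa_*+o(n).
\]
In the last step we used that $\theta_n$ is bounded and $\omega=b^{-n}V+O(1)$.

If two words have values of $x_n$ which differ by at least $c^n$, then the difference of their values of $\omega$ is an affine function of $\theta$, with slope at least $\beta^{-n}$ in modulus. Take $C_0$ large. By \eqref{eq:frostman}, outside a set of $\theta$ of probability $o(1)$, the pair $(\theta,\lfloor b^{-C_0n}\gamma\rfloor)$ determines $x_n$ up to $c^n$. It then determines $y_n$ up to $O(b^n)$. By Lemma~\ref{lem:cell}(i) it determines $Q_n$ up to $O(1)$ possibilities. Hence $H(Q_n)\le n\kappa_*+o(n)$, and Lemma~\ref{lem:cell}(ii) gives $\kappa\le\kappa_*$.
\end{proof}

\section{Entropy inside a cell}\label{sec:small}

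In this section and the next we assume that $\kappa<\kappa_x+\chi_y$. Then
\begin{equation}\label{eq:cellknown}
H(Q_n\mid\xi)=o(n),\qquad H(Q_n)=A(n)+O(1)=n\kappa+o(n).
\end{equation}
For $\beta<1$ the first relation is Proposition~\ref{prop:slope}. For $\beta\ge1$ it follows from Lemma~\ref{lem:cell}(i), because $\beta^{-n}z_n=O(n)$. The second relation follows from the first, from $I(Q_n;\xi)\le n\kappa$, and from Lemma~\ref{lem:cell}(ii). If $\beta>1$, then Proposition~\ref{prop:proj} also gives
\begin{equation}\label{eq:horizontal}
\kappa<\kappa_*+\chi_x .
\end{equation}

\subsection{The observations are not smooth}
Put
\[
\sco_t^y:=\E[Z_y\mid O_t],\qquad\sco_t^x:=\E[Z_x-\beta^{-t}z_tZ_y\mid O_t].
\]
Then $\E(\sco_t^y)^2$ and $\E(\sco_t^x)^2$ are the Fisher informations of $O_t$ for translations by $(0,b^t,0)$ and $(c^t,0,0)$.

\begin{lemma}\label{lem:fisher}
We have $\liminf_t\E(\sco_t^y)^2>0$. If $\beta>1$, then also $\liminf_t\E(\sco_t^x)^2>0$.
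\end{lemma}

\begin{proof}
Conditioning on $i_1$ gives $\|\sco_t^y\|_2\le\|\sco_{t-1}^y\|_2$. For $\beta>1$ it gives $\|\sco_t^x\|_2\le\|\sco_{t-1}^x\|_2+C\beta^{-t}$. So both norms converge.

Suppose that $\|\sco_t^y\|_2\to0$. Fix $M\ge2$ and let $O_t^*:=O_t+(0,b^{t-M}Z^*,0)$, where $Z^*$ is a new standard Gaussian. By de Bruijn's inequality, $\Ent(O_t^*)\le\Ent(O_t)+\frac12b^{-2M}\|\sco_t^y\|_2^2$. Given $\ii|_t$ both variables are Gaussian, and $\Ent(O_t^*\mid\ii|_t)\ge\Ent(O_t\mid\ii|_t)+M\chi_y$. So, as $t\to\infty$,
\begin{equation}\label{eq:upper}
I(\ii|_t;O_t^*)\le A(t)-M\chi_y+o(1).
\end{equation}

On the other hand, $O_t^*$ provides the data of Lemma~\ref{lem:cell}(i) for $n=t-M$, with $R=O(M+|Z|+|Z^*|)$. It also determines $c^{-t}x_t$ up to $|Z|$. Hence
\[
I(\ii|_t;O_t^*)\ge H(Q_{t-M})+H(\lfloor c^{-t}x_t\rfloor\mid\ii|_{t-M})-O(\log M)\ge A(t-M)+M\kappa_x-o(M).
\]
Together with \eqref{eq:upper} this gives $\liminf_t(A(t)-A(t-M))\ge M(\kappa_x+\chi_y)-o(M)$. By \eqref{eq:cellknown}, $\kappa\ge\kappa_x+\chi_y$, a contradiction.

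Now let $\beta>1$ and suppose that $\|\sco_t^x\|_2\to0$. Repeat the argument with $O_t^*:=O_t+(c^{t-M}Z^*,0,0)$. Then \eqref{eq:upper} holds with $\chi_x$ in place of $\chi_y$. This time $O_t^*$ determines $b^{-t}y_t$ up to $O(|Z|)$. Let $n=t-M$. For large $t$, given $\ii|_n$, the variable $b^{-t}y_t$ is a constant plus $b^{-M}(y'+\theta_nx')+O(1)$. So $H(\lfloor b^{-t}y_t\rfloor\mid\ii|_{t-M})\ge M\kappa_*-o(M)$. We obtain $\kappa\ge\kappa_*+\chi_x$, which contradicts \eqref{eq:horizontal}.
\end{proof}

\subsection{Small perturbations are visible}
For $X=(u,d,v)$ we have $G_t^{-1}U_XG_t=U_{X(t)}$, where
\[
X(t)=(u(t),d(t),v(t)):=\big(c^{-t}u,\ \beta^{-t}d,\ b^{-t}(v+dx_t-uz_t)\big).
\]
Let $\overline e$ and $\varsigma^2$ be the mean and the variance of $d_{i_1}/c$. For $t\ge0$ define
\[
\|X\|_t:=\begin{cases}
b^{-t}|(u,d,v)|,&\text{if }\beta<1,\\
b^{-t}\big|\big((1+\varsigma\sqrt t)u,\ d,\ v-\overline etu\big)\big|,&\text{if }\beta=1,\\
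|(c^{-t}u,\ b^{-t}d,\ b^{-t}v)|,&\text{if }\beta>1 .
\end{cases}
\]
These norms satisfy the growth condition \eqref{eq:growth}, and $\E|X(t)|^2\le C\|X\|_t^2$. Let $\Delta_t(X)$ be the $L^1$ distance between the laws of $U_XO_t$ and $O_t$.

\begin{lemma}\label{lem:visible}
There is $K$ such that, for all large $t$ and all $X$,
\[
\Delta_t(X)\le K\|X\|_t,\qquad\max_{t-K\le t'\le t}\Delta_{t'}(X)\ge K^{-1}\|X\|_t-K\|X\|_t^2 .
\]
\end{lemma}

\begin{proof}
We have $U_XO_t=G_t(U_{X(t)}Z)$. So Lemma~\ref{lem:taylor} gives the upper bound. It also gives $\Delta_t(X)\ge\tau_t(X)-C\|X\|_t^2$, where
\[
\tau_t(X):=\E\big|\E[u(t)Z_x+v(t)Z_y+d(t)(Z_z+Z_xZ_y)\mid O_t]\big| .
\]
It is enough to find $t'$, with $t-t'\ge0$ bounded, such that $\tau_{t'}(X)\ge C^{-1}\|X\|_{t'}$.

The variable $v(t)+d(t)Z_x-u(t)Z_z$ is a function of $O_t$. Indeed, it is obtained from $v(t)$ by replacing $x_t$ and $z_t$ with the corresponding coordinates of $O_t$. Therefore
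\begin{equation}\label{eq:tau}
\tau_t(X)\ge\E|v(t)\sco_t^y|-C(|u(t)|+|d(t)|).
\end{equation}
We estimate the first term by Lemmas~\ref{lem:fisher} and \ref{lem:anti}. Note that $|d(t)|\le c^t\|X\|_t$ in all cases.

\emph{Case 1: $\beta<1$, or $\beta=1$ and $\varsigma>0$.} Here $|u(t)|=o(\|X\|_t)$ uniformly in $X$. Also $v(t)=\langle e,\bV_t\rangle$, where $|e|=\|X\|_t$ and
\[
\bV_t=(1,x_t,z_t)\quad\text{or}\quad\bV_t=\Big(1,x_t,\frac{z_t-\overline et}{1+\varsigma\sqrt t}\Big),\quad\text{respectively}.
\]
The limit law is that of $(1,x,z)$ in the first case. In the second it is that of $(1,x,Z^*)$, with $Z^*$ a Gaussian independent of $x$, by the central limit theorem. By Lemma~\ref{lem:nondeg} it charges no hyperplane through the origin. So \eqref{eq:tau} gives the claim with $t'=t$.

\emph{Case 2: $\beta=1$ and $\varsigma=0$.} Now $z_t=\overline et$ and $\overline e\ne0$. Lemma~\ref{lem:anti} for $\bV_t=(1,x_t)$ gives
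\[
\tau_t(X)\ge rb^{-t}|(d,v-\overline etu)|-C(|u(t)|+|d(t)|),
\]
with a constant $r>0$. For one of $t'\in\{t,t-J\}$ we have $|v-\overline et'u|\ge J|\overline eu|/2$. A large constant $J$ gives the claim.

\emph{Case 3: $\beta>1$.} Now $v(t)=b^{-t}(v+dx_t)+O(|u(t)|)$. Put $q(t):=b^{-t}|(d,v)|$. For large $t$ we get $\tau_t(X)\ge rq(t)-C|u(t)|$, as before. Moreover $\tau_t$ is a seminorm and $\tau_t(u,0,0)=|u(t)|\,\E|\sco_t^x|$. So Lemma~\ref{lem:fisher} and \eqref{eq:holder} give $\tau_t(X)\ge r|u(t)|-Cq(t)$, after decreasing $r$. If $q(t)\le r|u(t)|/(2C)$, use the second bound with $t'=t$. Otherwise use the first with $t'=t-J$, for a large constant $J$. This works because passing from $t$ to $t-J$ multiplies $|u(t)|/q(t)$ by $\beta^{-J}$.
\end{proof}

The next statement uses the notion of an $\eta$-spread vector from Definition~\ref{def:spread}. The telescoping in its proof is adapted from \cite{OA,Ra}.

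\begin{proposition}\label{prop:few}
Fix $\eta>0$. Let $\cF$ be a function of $\ii|_n$ which determines $Q_n$. Consider the number of $t\ge0$ for which the conditional law of $\gamma_n$ given $\cF$ is $\eta$-spread for $\|\cdot\|_t$. Its expectation is $o(n)$, uniformly in $\cF$.
\end{proposition}

\begin{proof}
Fix a value of $\cF$ and put $Y_t:=O_{n+t}$. Then $Y_t=D^nU_{Q_n}U_{\gamma_n}O_t'$, where $O_t'$ is a copy of $O_t$ independent of $\ii|_n$. For $a,a'\in[0,1)^3$ we have $U_a^{-1}U_{a'}=U_X$, with $\|X\|_t$ comparable to $\|a-a'\|_t$. By Lemma~\ref{lem:visible}, (G1) and (G2) hold for all large $t$, with $B_t=\emptyset$. By Lemma~\ref{lem:gain}, the expectation in question is at most
\[
C_\eta+C_\eta\sum_{l=1}^M\sum_{t\ge0}I(\ii|_n;O_{n+t+l}\mid O_{n+t}),\qquad M=M(\eta).
\]

Fix $l$ and put $\Phi(t):=\Ent(O_{t+l}\mid O_t)-2t\log b$. The map $G_n$ has determinant $b^{2n}$, so
\[
I(\ii|_n;O_{n+t+l}\mid O_{n+t})=\Phi(n+t)-\Phi(t).
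\]
In particular $\Phi$ is non-decreasing. It is also bounded above. Indeed, $\Gamma:=G_tU_{(Z_x,Z_z,Z_y)}$ is the unique map of the form $U_XD^t$ which sends $0$ to $O_t$. So $\Gamma$ is a function of $O_t$. The law of $\Gamma^{-1}O_{t+l}$ has finite variance and does not depend on $t$. Hence the sum over $t$ equals $\sum_{0\le t<n}(\Phi(\infty)-\Phi(t))=o(n)$.
\end{proof}

\begin{corollary}\label{cor:exp}
Let $\lambda=c$. For all fixed non-negative integers $C_0$ and $l$,
\[
I_{C_0n}(x_n\mid\xi)=o(n),\qquad H(Q_n\circ\sigma^{ln}\mid\xi)=o(n).
\]
\end{corollary}

\begin{proof}
Fix $C_1$ and choose $C_2$ such that $\|\cdot\|_{C_2n}\ge e^{C_1n}|\cdot|$. Apply Lemma~\ref{lem:spread} to the consecutive norms $\|\cdot\|_t$, $0\le t\le C_2n$, and apply Proposition~\ref{prop:few} with $\cF=Q_n$. For every $\eta>0$ we get $H(\lfloor e^{C_1n}\gamma_n\rfloor\mid Q_n)\le\eta C_2n+o(n)$.

So, by \eqref{eq:cellknown}, $\xi$ determines the coefficients of $G_n$ to any fixed exponential precision, up to entropy $o(n)$. This gives the first claim. The second follows because $Q_n\circ\sigma^{ln}$ is the cell of $G_{ln}^{-1}G_{(l+1)n}$, and all the coefficients involved are at most $e^{O(n)}$ in modulus.
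\end{proof}

\subsection{The proof of Proposition \ref{prop:vertical}}
Fix $k$ and let $n=mk$. Denote by $(x^{(l)},y^{(l)},z^{(l)})$ the vector $(x_k,y_k,z_k)\circ\sigma^{lk}$, and put $\cE:=(x^{(0)},\dots,x^{(m-1)})$. The multiplication rule gives
\[
(z_n,y_n)=\sum_{l=0}^{m-1}\Big(\beta^{lk}z^{(l)},\ b^{lk}y^{(l)}+\beta^{lk}z^{(l)}(x_n-x_{(l+1)k})\Big).
\]
Fix the values of $Q_n$ and $\cE$. Then the first coordinate of $\gamma_n$ is fixed, and $\gamma_n$ takes its values in a sum of $m$ sets, each of cardinality at most $N^k$. On vectors with $u=0$ we have $\|\cdot\|_t=b^{-t}|\cdot|$. By Lemma~\ref{lem:sumset} with $\lambda=b$, the conditional law satisfies
\[
H(\gamma_n)\le O(1)+CN^km\,\eta\log^2(2/\eta)+C\,\#\{t\ge0:w_t(\gamma_n)\ge\eta\}.
\]
By Lemma~\ref{lem:spread} and Proposition~\ref{prop:few}, the last term is $o(n)$ on average. As $\eta$ is arbitrary, $H(G_n\mid Q_n,\cE)=o(n)$ for fixed $k$.

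Finally, $H(\cE\mid x_n)=mH(x_k)-H(x_n)\le n(H(x_k)/k-h_x)$. Using \eqref{eq:cellknown} we obtain
\[
\limsup_{m\to\infty}\tfrac1nH(G_n\mid x_n,\xi)\le H(x_k)/k-h_x .
\]
The right side tends to $0$ as $k\to\infty$. \qed

\section{The first coordinate of the cylinder}\label{sec:first}

Here we prove Proposition~\ref{prop:first}. Throughout this section $\lambda=c$. From Section~\ref{sec:small} we use only \eqref{eq:cellknown} and Corollary~\ref{cor:exp}.

\subsection{Three lemmas}
The entropy of $x_n$ may sit at arbitrarily small scales, but it sits in boundedly many windows.

\begin{lemma}\label{lem:windows}
For every $\varepsilon>0$ there is $K$ with the following property. For every $n$ there are at most $K$ intervals, each consisting of $n$ integers, such that the sum of $w_t(x_n)$ over all $t$ outside them is at most $\varepsilon n$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sumset} we can choose $\eta=\eta(\varepsilon)$ such that the $t$ outside $\mathcal T:=\{t:w_t(x_n)\ge\eta\}$ contribute at most $\varepsilon n$. By (I2), $w_{t+l}(x_{2n})\ge w_t(x_n)$ for $0\le l\le n$. So Lemma~\ref{lem:sumset}, applied to $x_{2n}$, shows that $\mathcal T+\{0,\dots,n\}$ has at most $C_\eta n$ elements. Hence an $n$-separated subset of $\mathcal T$ has at most $C_\eta$ elements.
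\end{proof}

Next we consider the information about the first digit and about the last digit:
\[
F(n,s):=I(i_1;x_n+c^sZ),\qquad L(n,s):=I(i_n;x_n+c^sZ).
\]
Conditioning on the digit in question gives
\begin{equation}\label{eq:FL}
I_s(x_n)=F(n,s)+I_{s-1}(x_{n-1})=L(n,s)+I_s(x_{n-1}).
\end{equation}
Both $F$ and $L$ are at most $\log N$ and are non-decreasing in $s$. Further digits act as independent noise, so $F$ is non-increasing in $n$. Conditioning on $i_1$ gives
\begin{equation}\label{eq:Lmono}
L(n+1,s+1)\le L(n,s).
\end{equation}
So $L$ is non-increasing in $n$ too. The next lemma says that as long as $L(\cdot,s)$ stays nearly constant, the later digits produce little entropy at scales near $c^s$.

\begin{lemma}\label{lem:noise}
If $m\ge2k$ and $t\le s$, then $w_t(x_m-x_k)\le\frac1kI_s(x_k)-L(m+s-t,s)$.
\end{lemma}

\begin{proof}
Put $m'=m-k+1$ and $t'=t-k+1$. By \eqref{eq:FL},
\[
w_t(x_m-x_k)=w_{t-k}(x_{m-k})=F(m',t')-L(m',t').
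\]
Also $I_s(x_k)=\sum_{l=0}^{k-1}F(k-l,s-l)\ge kF(m',t')$. Applying \eqref{eq:Lmono} $s-t'$ times gives $L(m',t')\ge L(m+s-t,s)$.
\end{proof}

The third lemma allows us to replace $\xi$ by cells, given which the blocks are independent.

\begin{lemma}\label{lem:swap}
Fix $K$. Put $k=Kn$ and $\bQ:=(Q_n\circ\sigma^{ln})_{0\le l<K}$. For every random variable $Y$,
\[
I(\ii|_k;Y\mid\xi)\ge I(\ii|_k;Y\mid\bQ)-o(n).
\]
If $Y$ is a function of $\ii|_k$ and of independent noise, the two informations differ by $o(n)$. The error terms do not depend on $Y$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:exp}, $H(\bQ\mid\xi)=o(n)$. By \eqref{eq:cellknown}, $H(\bQ)=k\kappa+o(n)$. Hence $I(\ii|_k;\xi\mid\bQ)=k\kappa-I(\bQ;\xi)=o(n)$. Since $\bQ$ is a function of $\ii|_k$,
\[
I(\ii|_k;Y\mid\xi)\ge I(\ii|_k;Y\mid\xi,\bQ)\ge I(\ii|_k;Y\mid\bQ)-I(\ii|_k;\xi\mid\bQ).
\]
In the second situation $Y$ and $\xi$ are independent given $\ii|_k$. Therefore
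\[
I(\ii|_k;Y\mid\xi)\le H(\bQ\mid\xi)+I(\ii|_k;Y\mid\xi,\bQ)\le o(n)+I(\ii|_k;Y\mid\bQ).\qedhere
\]
\end{proof}

\subsection{The proof of Proposition \ref{prop:first}}
Call a sequence of pairs of integers $(n,s)$ \emph{bad} if $n\to\infty$ and
\[
\liminf\tfrac1nI_s(x_n\mid\xi)>0 .
\]
We suppress the index of the sequence. Suppose that the proposition fails. Then bad sequences exist, since $I_s(x_n\mid\xi)\to H(x_n\mid\xi)$ as $s\to\infty$. By Corollary~\ref{cor:exp},
\begin{equation}\label{eq:super}
s/n\to\infty\quad\text{along every bad sequence.}
\end{equation}
Let $L_*$ be the infimum of $\liminf L(Kn,s)$ over all bad sequences and all integers $K\ge1$. Put $\delta:=\chi_x/6$. We construct a bad sequence which violates the definition of $L_*$.

\medskip
\emph{Step 1: choosing a window.}
Take a bad sequence and $K_0$ such that $L(K_0n,s)\le L_*+\delta$ for all its terms. We have $I_s(x_n\mid\xi)=\sum_{t<s}w_t(x_n\mid\xi)$ and $w_t(x_n\mid\xi)\le w_t(x_n)$. By Lemma~\ref{lem:windows} we can decrease $s$ so that, for some $\eta>0$ and all large $n$,
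\begin{equation}\label{eq:window}
I_s(x_n\mid\xi)-I_{s-n}(x_n\mid\xi)\ge\eta n .
\end{equation}
The new sequence is bad, and it still satisfies $L(K_0n,s)\le L_*+\delta$. By \eqref{eq:FL}, $I_s(x_k)=\sum_{l\le k}L(l,s)$. So we can fix a large $K$ such that, with $k:=Kn$,
\begin{equation}\label{eq:average}
I_s(x_k)\le(L_*+2\delta)k .
\end{equation}
Let $\bQ$ be as in Lemma~\ref{lem:swap}. By that lemma with $K=1$, inequality \eqref{eq:window} holds with $Q_n$ in place of $\xi$, up to an error $o(n)$. Given $\bQ$, the variable $x_k$ is the sum of $x_n$ and an independent variable. So (I2) gives
\begin{equation}\label{eq:signal}
I_s(x_k\mid\bQ)-I_{s-n}(x_k\mid\bQ)\ge\eta n-o(n).
\end{equation}

\medskip
\emph{Step 2: the later digits do not hide the window.}
Let $q$ be the largest integer such that $q\le s$ and $L(q,s)\ge L_*-\delta$. By the definition of $L_*$ and \eqref{eq:super}, $q$ exists for large $n$, and $q/n\to\infty$. Put $m_0:=\lfloor q/2\rfloor$ and let $2k\le m\le m_0$. Then $m+n\le q$. So Lemma~\ref{lem:noise} and \eqref{eq:average} give
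\[
w_t(x_m-x_k)\le3\delta=\chi_x/2\qquad\text{for }s-n\le t<s .
\]
By (I3), $j_t(x_m-x_k)$ is bounded below by a positive constant for $s-n<t\le s$.

Fix the value of $\bQ$. Put $\gamma:=x_k$ and $Y_t:=x_m+c^tZ$. The variable $x_m-x_k$ is independent of $(\gamma,\bQ)$. By Lemma~\ref{lem:taylor} and \eqref{eq:holder}, (G1) and (G2) hold in this range of $t$, with $B_t=\emptyset$ and with a constant independent of $n$ and $m$. Apply Corollary~\ref{cor:gain}, with $\eta/2$ in place of $\eta$, and average over $\bQ$. By \eqref{eq:signal}, $I(x_k;Y_s\mid\bQ)\ge2\eta'n$ for some constant $\eta'>0$ and all large $n$. Lemma~\ref{lem:swap} now gives
\begin{equation}\label{eq:persist}
I(\ii|_k;\,x_m+c^sZ\mid\xi)\ge\eta'n\qquad\text{for all }2k\le m\le m_0 .
\end{equation}

\medskip
\emph{Step 3: a new bad sequence.}
Split $\ii|_{m_0}$ into blocks of length $k$ and use the chain rule. Given $\ii|_{lk}$, the pair $(\xi,x_{m_0})$ is equivalent to $(\xi,x_{m_0-lk})\circ\sigma^{lk}$. Hence, by \eqref{eq:persist},
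\[
I_{s+m_0}(x_{m_0}\mid\xi)\ge\sum_{\substack{l\ge0\\ m_0-lk\ge2k}}I\big(\ii|_k;\,x_{m_0-lk}+c^{s+m_0-lk}Z\mid\xi\big)\ge\Big(\frac{m_0}k-2\Big)\eta'n .
\]
Since $k=Kn$ and $m_0/n\to\infty$, the sequence $(m_0,s+m_0)$ is bad. By \eqref{eq:super}, $s/m_0\to\infty$. So eventually $q<s$, and the maximality of $q$ gives $L(q+1,s)<L_*-\delta$. By \eqref{eq:Lmono},
\[
L(4m_0,s+m_0)\le L(3m_0,s)\le L(q+1,s)<L_*-\delta .
\]
This contradicts the definition of $L_*$. The proof of Proposition~\ref{prop:first}, and with it the proofs of Theorems~\ref{thm:set} and \ref{thm:measure}, are complete. \qed

\section{Examples}

\begin{example}
Let $\cS$ be diagonally homogeneous with $N=2$, $u_1\ne u_2$, $d_1\ne d_2$ and $b\ne c^2$. Suppose that $c$ is not a root of a non-zero polynomial with coefficients in $\{-1,0,1\}$. Then Assumption A holds. In particular, if $c>1/2$ and $0<b\le c$, then
\[
\dim_{\rm H}\Lambda=\min\Big\{2,\ 1+\frac{\log(2c)}{-\log b}\Big\}
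\]
for all $v_1,v_2$. In \cite{BRS} this is proved for $b<c/2$ and for $c$ outside a non-explicit set of dimension zero.
\end{example}

\begin{example}
Let $c=1/m$, where $m\ge2$ is an integer. Let the $u_i$ belong to $\{0,\frac1m,\dots,\frac{m-1}m\}$ and not be all equal. Let $0<b<c$ be transcendental, and let the $d_i$ be distinct rationals. Then $\cS$ satisfies Assumption B and has no exact overlaps, although $\cH$ may have them. Let $\mathbf q$ be the law of $u_{i_1}$. Theorem~\ref{thm:measure} gives
\[
\dim\nu=\frac{H(\mathbf q)}{\log m}+\min\Big\{1,\frac{H(\mathbf p)-H(\mathbf q)}{-\log b}\Big\}
\]
for every choice of the $v_i$, however the parallelograms overlap within the columns.
\end{example}

\begin{example}\label{ex:parabola}
Let $N=64$, and let $u_1,\dots,u_{64}$ be algebraic numbers which are linearly independent over $\mathbb Q$. Put $\epsilon_i=0$ for $i\le32$ and $\epsilon_i=1$ for $i>32$. Define
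\[
S_i(x,y):=\Big(\frac x4+u_i,\ \frac{u_ix}2+\frac y{16}+u_i^2+\epsilon_i\Big).
\]
The system $\cH$ has no exact overlaps and is exponentially separated. The linear parts are not simultaneously diagonalizable, and $\daff\cS=2$. The set $\Lambda$ has infinitely many points on the parabola $y=x^2$ and also has points off it, so it lies in no conic. However, $S_i$ acts on the coordinate $y-x^2$ by $t\mapsto t/16+\epsilon_i$. Hence $\dim_{\rm H}\Lambda\le5/4$.

Thus it is not enough to exclude invariant conics, even under exponential separation: one must exclude invariant foliations by parabolas. This should be kept in mind when comparing (A1) with the hypotheses in \cite[Section 1.5]{HR}.
\end{example}

\section{Appendix}

Here we collect the facts about Gaussian noise used above. For the standard inequalities of information theory see \cite{CT}.

\subsection{Information at a scale}
Fix $0<\lambda<1$. For a bounded random vector $X$ in $\R^k$, $k\le3$, and $t\in\Z$, put
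\begin{gather*}
I_t(X):=I(X;X+\lambda^tZ),\qquad w_t(X):=I_{t+1}(X)-I_t(X),\\
j(X,r):=\E\big|\E[Z\mid X+rZ]\big|^2,\qquad j_t(X):=j(X,\lambda^t).
\end{gather*}
We use the same notation for laws. Conditional versions are obtained by averaging over the conditional laws.

\begin{itemize}
\item[(I1)] These quantities are translation invariant, $I_t(\lambda X)=I_{t-1}(X)$, and $I_t(X)=H(\lfloor\lambda^{-t}X\rfloor)+O(1)$. If $X$ takes finitely many values, then $\sum_tw_t(X)=H(X)$.

\item[(I2)] We always couple the variables $Y_t=X+\lambda^tZ$ so that $Y_t$ is $Y_{t+1}$ plus an independent Gaussian. Then $w_t(X)=I(X;Y_{t+1}\mid Y_t)$, and $0\le w_t(X)\le k\log(1/\lambda)$. It follows that conditioning can only decrease $w_t$. In particular $w_t(X+X')\ge w_t(X)$ if $X$ and $X'$ are independent.

\item[(I3)] The Fisher information $r^{-2}j(X,r)$ is non-increasing in $r$. De Bruijn's identity gives $k\log(1/\lambda)-w_t(X)=\int_{\lambda^{t+1}}^{\lambda^t}j(X,r)\,dr/r$. Therefore
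\[
C^{-1}j_t(X)\le k\log(1/\lambda)-w_t(X)\le Cj_{t+1}(X).
\]
\end{itemize}
By de Bruijn's inequality we mean the analogous bound in one direction: adding $Z^*e$ to a random vector, where $e$ is a fixed vector, increases its differential entropy by at most half of its Fisher information for translations by $e$.

All the conditional expectations $\sco$ of the noise that we use have bounded fourth moments. So H\"older's inequality gives
\begin{equation}\label{eq:holder}
\E|\sco|\ge C^{-1}(\E\sco^2)^{3/2}.
\end{equation}

\begin{lemma}\label{lem:anti}
Let $\bV_t$ converge in law to a random vector whose law charges no hyperplane through the origin, and let $\varepsilon>0$. There is $r>0$ such that $\E|\langle e,\bV_t\rangle\sco|\ge r|e|$ for all large $t$, all vectors $e$, and all random variables $\sco$ with $\E\sco^2\ge\varepsilon$ and $\E\sco^4\le3$.
\end{lemma}

\begin{proof}
By \eqref{eq:holder}, $\E|\sco|\ge\varepsilon'$ for some $\varepsilon'=\varepsilon'(\varepsilon)>0$. By compactness of the unit sphere there is $r'>0$ such that $\PP(|\langle e,\bV_t\rangle|<r'|e|)\le\varepsilon'^2/8$ for all $e$ and all large $t$. By Cauchy--Schwarz this event contributes at most $\varepsilon'/2$ to $\E|\sco|$. Take $r=r'\varepsilon'/2$.
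\end{proof}

\begin{lemma}\label{lem:taylor}
Let $\Omega$ be independent of $Z=(Z_x,Z_y,Z_z)$, and let $X=(u,d,v)$ be a bounded function of $\Omega$. For a measurable $f$, let $\Delta$ be the $L^1$ distance between the laws of $Y=f(\Omega,Z)$ and $f(\Omega,U_XZ)$. Then
\[
\E\big|\E[uZ_x+vZ_y+d(Z_z+Z_xZ_y)\mid Y]\big|-C\E|X|^2\le\Delta\le C\E|X|,
\]
with an absolute constant $C$. The case $u=d=0$ covers a random shift of a one-dimensional noise.
\end{lemma}

\begin{proof}
Let $\varphi$ be the Gaussian density. For fixed $X$, the density of $U_XZ$ is
\[
\varphi\circ U_X^{-1}=\varphi\cdot\big(1+ux+vy+d(z+xy)\big)+\text{remainder}.
\]
The remainder has $L^1$ norm $O(|X|^2)$, and $\|\varphi\circ U_X^{-1}-\varphi\|_1=O(|X|)$. For $|X|\le1$ this is Taylor's formula, and for $|X|>1$ it is trivial. Push forward by $f$, which does not increase $L^1$ norms.
\end{proof}

\subsection{Pairs}
Decomposing a measure into equally weighted pairs of points is an idea of Varj\'u \cite{Va}, used also in \cite{OA,Ra}.

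\begin{definition}\label{def:spread}
A random vector $\gamma$ with finitely many values is \emph{$\eta$-spread} for a norm $\|\cdot\|$ if there is an exchangeable pair $(\gamma,\gamma')$ with $\PP(\eta\le\|\gamma-\gamma'\|\le1/\eta)\ge\eta$.
\end{definition}

\begin{lemma}\label{lem:spread}
Let $\|\cdot\|'\le K\|\cdot\|$ be Euclidean norms on $\R^k$. Let $Y$ and $Y'$ be obtained by adding to $\gamma$ Gaussians which are standard for $\|\cdot\|$ and for $\|\cdot\|'$. Then $I(\gamma;Y')-I(\gamma;Y)\le C_K$. If this difference is at least $\eta\in(0,1]$, then $\gamma$ is $(\eta^2/C_K)$-spread for $\|\cdot\|$.
\end{lemma}

\begin{proof}
Take the two noises independent. Let $\gamma'$ be a conditionally independent copy of $\gamma$ given $Y$, and put $R:=\|\gamma-\gamma'\|$. By the capacity bound for the Gaussian channel, the difference is at most
\[
I(\gamma;Y'\mid Y)\le\tfrac12K^2\,\E\|\gamma-\E[\gamma\mid Y]\|^2=\tfrac14K^2\,\E R^2 .
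\]
Both $Y-\gamma$ and $Y-\gamma'$ are standard Gaussians for $\|\cdot\|$, so $\E R^4\le C$. This proves the first claim. If $\E R^2\ge4\eta/K^2$, the Paley--Zygmund inequality gives $\PP(R^2\ge2\eta/K^2)\ge\eta^2/C_K$. By Markov's inequality, $\PP(R>C_K'\eta^{-1/2})\le\eta^2/(2C_K)$ for large $C_K'$. The second claim follows.
\end{proof}

The next lemma is a variant of \cite[Lemma 3.2]{OA} and of the entropy inequality in \cite{KK}. The idea of adding independent copies comes from there.

\begin{lemma}\label{lem:sumset}
Let $X$ take values in $E_1+\dots+E_n\subset\R^k$, where $\#E_l\le K$ for all $l$. Then for $0<\eta\le1$,
\[
\#\{t:w_t(X)\ge\eta\}\le CKn\log^2(2/\eta),\qquad\sum_{t:\,w_t(X)<\eta}w_t(X)\le CKn\,\eta\log^2(2/\eta),
\]
where $C$ depends only on $\lambda$.
\end{lemma}

\begin{proof}
If $w_t(X)\ge\eta$, then by Lemma~\ref{lem:spread} the vector $X$ is $\eta_1$-spread for $\lambda^{-t}|\cdot|$, with $\eta_1=\eta^2/C$. Take $m=\lceil1/\eta_1\rceil$ independent copies $(X_l,X_l')$ of the corresponding pair, and put $\Sigma:=X_1+\dots+X_m$. With probability at least $1/2$, some $l$ satisfies $\eta_1\le\lambda^{-t}|X_l-X_l'|\le1/\eta_1$.

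Condition on all the unordered pairs $\{X_l,X_l'\}$, and on all the $X_l$ except the first one with this property. Then $\Sigma$ is uniform on two points at that distance. For such a law $I_{t+R}-I_{t-R}\ge\frac12\log2$, where $R=\lceil C\log(2/\eta)\rceil$. By (I2),
\[
\sum_{|t'-t|\le R}w_{t'}(\Sigma)\ge\tfrac14\log2 .
\]
The law of $\Sigma$ does not depend on $t$, and $\Sigma$ takes at most $(m+1)^{Kn}$ values. Summing over $t$ and using (I1) gives the first bound. The second sum is at most $\int_0^\eta\#\{t:w_t(X)\ge r\}\,dr$.
\end{proof}

\subsection{Pairs give information}
Let $\gamma$ be a random vector with finitely many values, and let $Y_t$ be random variables. Write $\Delta_t(a,a')$ for the $L^1$ distance between the conditional laws of $Y_t$ given $\gamma=a$ and given $\gamma=a'$. Let $\|\cdot\|_t$ be norms such that, for a large integer $K$,
\begin{equation}\label{eq:growth}
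K^{-1}e^{l/K}\|\cdot\|_t\le\|\cdot\|_{t+l}\le e^{Kl}\|\cdot\|_t\qquad(l\ge0).
\end{equation}
Given exceptional sets $B_t$, we consider the following conditions.
\begin{itemize}
\item[(G1)] $\Delta_t(a,a')\le K\|a-a'\|_t$.
\item[(G2)] $\max_{t-K\le t'\le t}\Delta_{t'}(a,a')\ge K^{-1}\|a-a'\|_t-K\|a-a'\|_t^2$ whenever $a\notin B_t$.
\end{itemize}

\begin{lemma}\label{lem:gain}
For every $\eta>0$ there are integers $J,M$ with $M>J+K$, and $\delta>0$, depending only on $\eta$ and $K$, with the following property. Suppose that (G1) holds at time $t-M$ and (G2) holds at time $t-J$. If $\gamma$ is $\eta$-spread for $\|\cdot\|_t$ and $\PP(\gamma\in B_{t-J})\le\eta/2$, then
\[
\sum_{l=1}^MI(\gamma;Y_{t-M+l}\mid Y_{t-M})\ge\delta .
\]
\end{lemma}

\begin{proof}
Call a pair $\{a,a'\}$ good if $\eta\le\|a-a'\|_t\le1/\eta$ and one of its points lies outside $B_{t-J}$. Choose $J$ so large that good pairs satisfy $\|a-a'\|_{t-J}\le1/(2K^2)$. By (G2), each good pair has $\Delta_{t'}\ge\delta_0:=e^{-KJ}\eta/(2K)$ for some $t'\in[t-J-K,t-J]$. By (G1), we can choose $M>J+K$ so that each good pair has $\Delta_{t-M}\le\delta_0^2/16$.

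Take the exchangeable pair $(\gamma,\gamma')$, with $\gamma'$ conditionally independent of the $Y$'s given $\gamma$. Put $P:=\{\gamma,\gamma'\}$. Then $P$ is good with probability at least $\eta/2$, and $\gamma$ is uniform on $P$ given $P$. The information that an observation carries about a uniform choice between two laws at $L^1$ distance $\Delta$ lies between $\Delta^2/8$ and $\Delta$. So, for a good pair,
\[
I(\gamma;Y_{t'}\mid Y_{t-M},P=\{a,a'\})\ge\delta_0^2/8-\delta_0^2/16 .
\]
Since $I(\gamma;Y_{t'}\mid Y_{t-M})\ge I(\gamma;Y_{t'}\mid Y_{t-M},P)$, we can take $\delta=\eta\delta_0^2/32$.
\end{proof}

\begin{corollary}\label{cor:gain}
Let $\|\cdot\|_t=\lambda^{-t}|\cdot|$, and suppose that each $Y_t$ is a function of $Y_{t+1}$ and of independent noise. Assume (G1) for $T_0\le t\le T_1$ and (G2) for $T_0+K\le t\le T_1$. Then for $0<\eta\le1$,
\[
I_{T_1}(\gamma)-I_{T_0}(\gamma)\le\eta(T_1-T_0)+\frac C{\eta^2}\sum_{t=T_0+K}^{T_1}\PP(\gamma\in B_t)+C'\big(1+I(\gamma;Y_{T_1}\mid Y_{T_0})\big).
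\]
Here $C$ depends only on $\lambda$, and $C'$ depends only on $\lambda$, $\eta$ and $K$.
\end{corollary}

\begin{proof}
The left side is the sum of the bounded terms $w_t(\gamma)$, $T_0\le t<T_1$. So it is enough to count the $t$ with $w_t(\gamma)\ge\eta$. At these times $\gamma$ is $\eta_1$-spread, with $\eta_1=\eta^2/C$, by Lemma~\ref{lem:spread}. Apply Lemma~\ref{lem:gain} with $\eta_1$, and discard the first $M$ times.

At most $2\eta_1^{-1}\sum_t\PP(\gamma\in B_t)$ of the remaining times have $\PP(\gamma\in B_{t-J})>\eta_1/2$. Each of the others has $I(\gamma;Y_t\mid Y_{t-M})\ge\delta/M$. By the chain rule these informations add up to at most $M\,I(\gamma;Y_{T_1}\mid Y_{T_0})$.
\end{proof}

\end{document}
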